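\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\rf}[1]{\mbox{(\ref{#1})}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\dv}{{\rm div}\,}
\begin{document}

\title{Closed zero mean curvature surfaces in spatially compact space-times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We use a min-max method to construct closed space-like zero mean curvature surfaces, possibly with singular points, in spatially compact space-times which expand at one time and contract at a later time. No symmetry and no energy condition is assumed, and in dimension four the topology is arbitrary.
\end{abstract}

Minimal surfaces in a closed Riemannian manifold can be produced from its topology. Sacks and Uhlenbeck \cite{SU} found a branched minimal sphere whenever some higher homotopy group is non zero. Schoen and Yau \cite{SY}, and Sacks and Uhlenbeck \cite{SU2}, found a branched minimal surface for each surface subgroup of the fundamental group. There is also an existence theorem for space-like hypersurfaces of a spatially compact space-time, where area is maximized. Gerhardt \cite{Ge} showed that a maximal hypersurface lies between an expanding Cauchy hypersurface and a later contracting one.

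A space-like surface in a space-time of dimension four or more has both space-like and time-like normals. The second variation of its area has infinitely many directions of each sign, and a bound on the Dirichlet energy of a map controls none of its norms. Palmer \cite{P} raised the question of how far variational methods can nevertheless be applied to the zero mean curvature equation. He proved that solutions in ${\bf R}^4_1$ which are spherical graphs minimize area in a class of marginally trapped surfaces. Al\'{\i}as and Palmer \cite{AP} had obtained a related inequality for the second variation under the Null Convergence Condition. Both results concern a surface which is already given.

The existence and regularity theory known to us for harmonic maps of surfaces into space-times assumes a static or stationary target \cite{Gr,Z,HJLZ}. The energy is then quadratic and concave in the time coordinate. For time dependent metrics, Wall \cite{W} proposed to minimize area in a homology class of each Cauchy hypersurface and then to maximize over the hypersurfaces. That argument uses an energy condition and does not establish regularity. It also yields nothing when there is no homology, as in a universe modelled on $S^3$.

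In this paper we prove the theorems of Sacks--Uhlenbeck and Schoen--Yau for time dependent Lorentzian metrics of any dimension, under a barrier condition like Gerhardt's. It follows that every four dimensional space-time with such barriers contains a closed zero mean curvature surface. The idea of the proof is as follows. We regularize the spatial part and the time part of the energy with opposite signs, and find critical points by a linking argument. The main difficulty is to bound these critical points, since the two parts of the energy may cancel. We let the two regularizing exponents move in opposite directions, which makes the critical value monotone and forces the critical points to be almost conformal. A conformal map into a Lorentzian manifold has non negative energy density, so there is almost no cancellation between different points. Cancellation at a single point is then controlled by the equation for the time coordinate, which is a scalar equation.

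Two questions remain open. We show that the singular set of our surfaces is small, but not that it is empty. We also do not treat space-times which, like de Sitter space, first contract and then expand. There the boosts carry closed zero mean curvature surfaces out of every compact set.

The proof owes its regularization and its local estimates to \cite{SU}. The monotonicity argument is Struwe's \cite{St}, and it was applied to the $\alpha$-energy by Lamm \cite{La}. Finite dimensional approximation of the time coordinate was used for geodesics by Benci, Fortunato and Masiello \cite{BFM}. Barriers of the kind we use appear in \cite{EW,MWW}.

\section{Main result}

Let $(M,g)$ be a connected, globally hyperbolic space-time of dimension at least three. A space-like hypersurface with future unit normal $\nu$ has second fundamental form $K(v,w)=g(\nabla_v\nu,w)$. We will call it {\it two-expanding} if the trace of $K$ over every tangent two-plane is positive, and {\it two-contracting} if all of these traces are negative.

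By a {\it closed zero mean curvature surface} we will mean a non constant smooth map $Y$ from a closed, connected Riemann surface to $M$ which is harmonic and weakly conformal,
\begin{equation}
\label{zmc}
\nabla_{\bar z}Y_z=0\:,\qquad g(Y_z,Y_z)=0\:.
\end{equation}
Then $Y^*g=\lambda|dz|^2$, and $\lambda\ge 0$ because two time-like vectors are never orthogonal. Where $\lambda>0$, the map is a space-like immersion and \rf{zmc} says that ${\vec H}=0$. The points with $\lambda=0$ are called {\it singular}. At such a point $dY$ either vanishes or has a null line as its image.

\begin{theorem}
\label{T1}
Let $S_-$ and $S_+$ be compact, smooth, space-like Cauchy hypersurfaces of $M$, with $S_+$ in the chronological future of $S_-$. Assume that $S_-$ is two-expanding and that $S_+$ is two-contracting, and let $U$ be the open region between them.

(i) If $\pi_i(S_-)\ne 0$ for some $i\ge 2$, then there is a closed zero mean curvature surface $Y:S^2\rightarrow U$.

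(ii) Let $\Sigma$ be a closed orientable surface of positive genus and let $G\subset \pi_1(S_-)$ be a subgroup isomorphic to $\pi_1(\Sigma)$. Then, for some conformal structure on $\Sigma$, there is a closed zero mean curvature surface $Y:\Sigma\rightarrow U$ which maps $\pi_1(\Sigma)$ isomorphically onto a conjugate of $G$.

In both cases the singular set is closed and is contained in a countable union of smooth arcs. In particular, $Y$ is a space-like immersion with ${\vec H}=0$ on an open dense set of full measure.
\end{theorem}

\begin{cor}
If $\dim M=4$, then $U$ contains a closed zero mean curvature surface, whatever the topology of $S_-$.
\end{cor}
{\it Proof.} If (i) does not apply, then $S_-$ is an aspherical three-manifold. By geometrization \cite{AFW}, either its fundamental group contains ${\bf Z}^2$ or it is finitely covered by a closed hyperbolic manifold. In the second case it has a surface subgroup by the theorem of Kahn and Markovic \cite{KM}. So (ii) applies. {\bf q.e.d.}\\[4mm]
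{\it Remark} The hypothesis involves only two hypersurfaces and is open in the $C^1$ topology on metrics. It holds in every recollapsing closed Friedmann model. The slices of a non flat Kasner metric are also two-expanding, even though one direction contracts, because the sum of any two Kasner exponents is positive.\\[4mm]
{\it Remark} We will see at the end of the paper that neither barrier can be omitted, and that it is not enough to prescribe the signs of their mean curvatures.\\

We first put the metric in a convenient form. By \cite{BS} there are smooth functions $t_\pm$, increasing towards the future and with time-like gradients, such that $S_\pm=\{t_\pm=0\}$. Let $t=(t_-+t_+)/(t_--t_+)$. It equals $\pm1$ on $S_\pm$, and $dt$ is a positive multiple of $t_-dt_+-t_+dt_-$, which is time-like on the compact set ${\bar U}$. Following the gradient lines of $t$, we identify a neighborhood of ${\bar U}$ with a product of an interval and $S:=S_-$. There
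$$g=-N^2dt^2+h_t\:,\qquad K=\partial_th/2N\:.$$

We change $g$ outside ${\bar U}=[-1,1]\times S$ and extend it to ${\bf R}\times S$. Let $\chi(t)$ be smooth and non decreasing, equal to $t$ on $[-1,1]$, locally constant for $|t|\ge2$, and with range close to $[-1,1]$. Let $\psi(t)$ be smooth and bounded with bounded derivatives, zero on $[-1,1]$, and with $t\psi'>0$ elsewhere. Replace $N$ by $N(\chi(t),\cdot)$ and $h_t$ by $e^{-\psi(t)}h_{\chi(t)}$. Then $N$ and $h$ are bounded above and below, their derivatives are bounded, and:
\begin{itemize}
\item[(A)] the slices $t\ge1$ are two-contracting and the slices $t\le-1$ are two-expanding;
\item[(B)] $t\,\partial_th\le0$ and $\partial_tN=0$ hold for $|t|\ge2$.
\end{itemize}
We embed $S$ in some ${\bf R}^L$ and write maps as $Y=(t,x):\Sigma\rightarrow{\bf R}\times S\subset{\bf R}^{1+L}$. Norms such as $|dx|$ and $|dY|$ are Euclidean in the target.

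In case (i), let $\Sigma$ be the round sphere, let ${\cal T}$ be a single point $j_0$ and put $P=0$. In case (ii), let ${\cal T}$ be the Teichm\"uller space of $\Sigma$. We represent it by a smooth family of metrics $\gamma_j$ which have curvature $-1$, or are flat with unit area if $\Sigma$ is a torus. Fix $j_0\in{\cal T}$. Let ${\cal D}(j)$ be the energy of a harmonic map $(\Sigma,\gamma_j)\rightarrow(\Sigma,\gamma_{j_0})$ homotopic to the identity, and put $P=\log({\cal D}/{\cal D}(j_0))$. This function is smooth, proper and non negative (see \cite{Tr}; for the torus it is elementary). Under a variation ${\dot\gamma}$ of the metric it changes by $-\frac12\int\langle T_P,{\dot\gamma}\rangle$, where $T_P$ is the stress tensor of the harmonic map divided by its energy. Thus $T_P$ is trace free and divergence free, and
\begin{equation}
\label{TP}
\int_\Sigma|T_P|\le2\:.
\end{equation}
Trace free, divergence free symmetric tensors will be called TT, and $T^\circ$ will denote the trace free part of $T$. Norms and integrals on $\Sigma$ refer to $\gamma_j$.

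For $1<\alpha\le2$ and $s\ge0$, define
$$w_\alpha(s)=(1+s)^{\alpha-1}-1\:,\qquad R_\alpha(s)=\int_0^sw_\alpha(r)\:dr\:,$$
$$\Lambda_\alpha(s)=\partial_\alpha R_\alpha(s)=\int_0^s(1+r)^{\alpha-1}\log(1+r)\:dr\:.$$
Integrating only over $[s/2,s]$ shows that $8\Lambda_\alpha\ge s(1+s)^{\alpha-1}\log(1+s)$. From this and an integration by parts we get, with an absolute constant $C$,
\begin{equation}
\label{elem}
\begin{array}{c}
R_\alpha\le sw_\alpha\le C(\alpha-1)\Lambda_\alpha\:,\qquad sw_\alpha-R_\alpha\le(\alpha-1)(1+s)^\alpha\:,\\[2mm]
(1+s)^\alpha\log(e+s)\le C(1+\Lambda_\alpha)\:.
\end{array}
\end{equation}
Let $m$ be a positive integer. For $p\in[0,m]$ put
$$\alpha=1+e^{p-2m}\:,\qquad\beta=1+e^{-p-2m}\:,$$
and let $W(t)=(|t|-2)_+^2$. On ${\cal T}\times X\times W^{1,2\beta}(\Sigma)$, where $X=W^{1,2\alpha}(\Sigma,S)$, we consider the $C^1$ functional
\begin{equation}
\label{E}
E_p(j,x,t)=\frac12\int_\Sigma{\cal L}-e^{-p}\int_\Sigma W(t)+\frac{P(j)}{m}\:,
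\end{equation}
$${\cal L}=h_t(dx,dx)-N^2|dt|^2+R_\alpha(|dx|^2)-R_\beta(|dt|^2)\:.$$
Since $\alpha$ increases with $p$ and $\beta$ decreases, $E_p$ is non decreasing in $p$. Its derivative is
\begin{equation}
\label{ent}
E'_p=\frac12\int_\Sigma\Bigl[(\alpha-1)\Lambda_\alpha(|dx|^2)+(\beta-1)\Lambda_\beta(|dt|^2)\Bigr]+e^{-p}\int_\Sigma W(t)\:.
\end{equation}
We abbreviate $w_\alpha=w_\alpha(|dx|^2)$ and $w_\beta=w_\beta(|dt|^2)$. The Euler--Lagrange equation for $t$ is
\begin{equation}
\label{teq}
\int_\Sigma(N^2+w_\beta)\langle dt,d\varphi\rangle=\int_\Sigma\Bigl[\frac12\partial_th(dx,dx)-N\partial_tN|dt|^2-e^{-p}W'(t)\Bigr]\varphi\:.
\end{equation}

Choose increasing finite dimensional spaces $V_k\subset C^\infty(\Sigma)$ whose union is dense in $C^1(\Sigma)$. We give ${\cal T}$ a complete Riemannian metric and $X$ its usual complete Finsler metric.

\begin{lemma}
\label{PS}
Fix $m$ and $p$. Let $(j_i,x_i,t_i)$ be a bounded sequence in ${\cal T}\times X\times W^{1,2\beta}$ with $t_i\in V_{k_i}$, where $k_i$ is constant or tends to infinity. Assume that the differential of $E_p|_{{\cal T}\times X\times V_{k_i}}$ at $(j_i,x_i,t_i)$ tends to zero. Then a subsequence converges in norm.
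\end{lemma}
{\it Proof.} We can assume that $j_i$ converges and that $(x_i,t_i)\rightarrow(x,t)$ weakly and uniformly. Choose $v_i\in V_{k_i}$ with $v_i\rightarrow t$ in $W^{1,2\beta}$. Let $\Pi$ be the orthogonal projection onto $TS$, and extend $h$ to a positive definite form on ${\bf R}^L$. We apply the differential to the bounded variations $\Pi(x_i)(x_i-x)$ and $t_i-v_i$. Note that
$$d\bigl[\Pi(x_i)(x_i-x)\bigr]=dx_i-dx+O\bigl(|x_i-x|(|dx_i|+|dx|)\bigr)\:.$$
Every term in which the variation is not differentiated is bounded in $L^1$ and is multiplied by a function tending uniformly to zero. With $h$ and $N$ evaluated at $(t_i,x_i)$, we are left with
$$\int h(dx_i,dx_i-dx)+w_\alpha(|dx_i|^2)\langle dx_i,dx_i-dx\rangle\rightarrow0\:,$$
$$\int\bigl(N^2+w_\beta(|dt_i|^2)\bigr)\langle dt_i,dt_i-dt\rangle\rightarrow0\:.$$
By weak convergence, the same limits hold if $dx_i$ and $dt_i$ are replaced by $dx$ and $dt$ everywhere except in the differences. Subtracting, and using the uniform convexity of $|\xi|^2+R_\alpha(|\xi|^2)$, we obtain $\int|dx_i-dx|^{2\alpha}\rightarrow0$. In the same way $\int|dt_i-dt|^{2\beta}\rightarrow0$. {\bf q.e.d.}

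\begin{lemma}
\label{minmax}
There is a constant $C_0$ with the following property. For each $m$ there are $p\in(0,m)$ and a critical point $(j,x,t)$ of $E_p$ at which
\begin{equation}
\label{bounds}
E_p\le C_0\:,\qquad E_p'\le2C_0/m\:.
\end{equation}
In case (i) the map $(t,x)$ is not constant. In case (ii), $x$ maps $\pi_1(\Sigma)$ isomorphically onto a conjugate of $G$.
\end{lemma}
{\it Proof.} In case (ii), put $d=0$ and let $\zeta:\Sigma\rightarrow S$ be a smooth map inducing an isomorphism onto $G$. In case (i), let $\pi_{d+2}(S)$ be the first non zero group among $\pi_2,\pi_3,\dots$. Represent a non zero element of it by a smooth family $\zeta_y:S^2\rightarrow S$, where $y$ runs over the closed unit ball $B^d$ and $\zeta_y$ is constant for $y\in\partial B^d$.

Let $B$ be a closed ball about the origin of $V_k$. Put $Q=B^d\times B$ and $\Gamma_0(y,v)=(j_0,\zeta_y,v)$. Dropping the negative terms of \rf{E} shows that $E_p\circ\Gamma_0\le C_0$, with $C_0>0$ independent of $m$, $p$, $k$ and $B$. On $\partial B^d\times B$ we have $E_p\circ\Gamma_0\le0$. We take $B$ so large that $E_p\circ\Gamma_0\le-1$ on $B^d\times\partial B$ for all $p\in[0,m]$. Define
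$$c_k(p)=\inf_\Gamma\max_QE_p\circ\Gamma\:,$$
where $\Gamma:Q\rightarrow{\cal T}\times X\times V_k$ is continuous and is homotopic to $\Gamma_0$ relative to $\partial Q$. As $p$ increases, $E_p$ increases and $X$ shrinks. Hence $c_k$ is non decreasing, and $c_k\le C_0$.

We next bound $c_k$ from below. In case (ii) the $V_k$ component of $\Gamma$ must vanish somewhere, and there $E_p\ge0$. So $c_k\ge0$.

In case (i), let ${\tilde S}$ be the universal cover of $S$ and let ${\cal C}=C^0(S^2,{\tilde S})$. Let ${\cal O}\subset{\cal C}$ be the open set of maps with image in a small ball, of fixed radius, about the image of the north pole. It deformation retracts onto the constant maps. By the evaluation fibration and the Hurewicz theorem, a lift of $\zeta$ represents a non zero class in $H_d({\cal C},{\cal O})$. By the K\"unneth formula, the lift of $\Gamma_0$, and hence that of $\Gamma$, represents a non zero class in the homology of $({\cal C},{\cal O})\times(V_k,V_k\setminus\{0\})$. Therefore $\Gamma$ passes through a point with $t\equiv0$ and with the lift of $x$ outside ${\cal O}$. At that point $E_p\ge c\int|dx|^{2\alpha}$. By Morrey's inequality it follows that $c_k(p)\ge b>0$, where $b$ does not depend on $k$.

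In both cases, then, $0\le c_k(p)\le C_0$, and $c_k(p)$ exceeds the maximum of $E_p\circ\Gamma_0$ on $\partial Q$. Fatou's lemma gives $\int_0^m\liminf_kc_k'\:dp\le C_0$. We fix $p\in(0,m)$ at which every $c_k$ is differentiable and such that $c_k'(p)\le2C_0/m$ for infinitely many $k$. Consider one such $k$ and write $c=c_k(p)$.

Let $p_i=p+\epsilon_i$ with $\epsilon_i\downarrow0$, and choose $\Gamma_i$, admissible for $p_i$, with $\max E_{p_i}\circ\Gamma_i\le c_k(p_i)+\epsilon_i^2$. Let $Z_i$ be the set of points of $\Gamma_i(Q)$ where $E_p\ge c-\epsilon_i^2$. On $Z_i$,
\begin{equation}
\label{quot}
(E_{p_i}-E_p)/\epsilon_i\le c_k'(p)+o(1)\:.
\end{equation}
Since $\Lambda_\alpha$ increases with $\alpha$, the left hand side dominates a fixed positive multiple of
$$\int\Lambda_\alpha(|dx|^2)+\Lambda_{\beta(p_i)}(|dt|^2)+W(t)\:.$$
So the negative terms of $E_{p_i}$ are bounded on $Z_i$, and hence $P(j)$ is bounded there. Since $P$ is proper, the sets $Z_i$ are uniformly bounded in ${\cal T}\times X\times V_k$.

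We claim that there are points at distance $o(1)$ from $Z_i$ at which $E_p\rightarrow c$ and the differential of $E_p|_{{\cal T}\times X\times V_k}$ tends to zero. If not, there is a small $\eta>0$ such that, for infinitely many $i$, this differential has norm at least $\eta$ at all points within distance $\eta$ of $Z_i$ where $|E_p-c|\le\eta$. A pseudo-gradient flow supported in that set fixes $\Gamma_0(\partial Q)$ and does not increase $E_p$. Since $\max E_p\circ\Gamma_i\le c+O(\epsilon_i)$, for large $i$ it carries $Z_i$ below the level $c$. The rest of $\Gamma_i(Q)$ is already below that level, which contradicts the definition of $c$.

By Lemma \ref{PS} these points subconverge to a critical point of the restricted functional, at the level $c_k(p)$. It is also a limit of points of $Z_i$. The integrands in \rf{quot} are non negative, so Fatou's lemma gives $E_p'\le2C_0/m$ at this point.

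Finally we let $k\rightarrow\infty$. By \rf{ent}, the negative terms of $E_p$ are bounded at the critical points just found, and therefore so is $P$. These points form a bounded sequence, and Lemma \ref{PS} applies again. The limit is a critical point of $E_p$ which satisfies \rf{bounds}. In case (i) it has $E_p\ge b$, whereas $E_p\le0$ at constant maps. In case (ii), $x$ is homotopic to $\zeta$. {\bf q.e.d.}\\[4mm]
From now on $Y_m=(t,x)$ denotes the map found in Lemma \ref{minmax}, and $j_m$ denotes its conformal structure. Note that $1<\beta\le\alpha\le1+e^{-m}$.

\begin{lemma}
\label{reg}
For large $m$ the map $Y=Y_m$ is smooth, $|t|\le2$ holds, and
\begin{equation}
\label{ineq}
|\Delta Y|\le C(\alpha-1)|\nabla^2Y|+C|dY|^2\:,
\end{equation}
where $C$ does not depend on $m$.
\end{lemma}
{\it Proof.} Take $\varphi=(t-2)_+$ in \rf{teq}. The left hand side is non negative, and by (B) the right hand side is at most $-e^{-p}\int W'(t)\varphi$. Hence $t\le2$, and similarly $t\ge-2$. So $W$ drops out of the equations.

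We show that $Y\in W^{2,2}$ by difference quotients, allowing the constants in this paragraph to depend on $m$. Since $Y$ is continuous, we can work in coordinates on $S$, over a small disc on which $x$ has oscillation $\omega$. Let $\eta$ be a cutoff function and let $\delta$ be a difference quotient in a coordinate direction. Let $A$ and $F$ be the sums of $(1+|dx|^2)^{1/2}$ and $(1+|dt|^2)^{1/2}$, respectively, with their translates. Apply $\delta$ to the equations for $x$ and $t$, and test them with $\eta^2\delta x$ and $\eta^2\delta t$. The two equations are coupled only through the quadratic terms of ${\cal L}$, so Young's inequality gives
\begin{eqnarray*}
I&:=&\int\eta^2\bigl(A^{2\alpha-2}|\delta dx|^2+F^{2\beta-2}|\delta dt|^2\bigr)\\
&\le&C\int\eta^2A^{2\alpha}|\delta x|^2+C\int\eta^2(A^2+F^2)|\delta Y|^2+C_\eta\:.
\end{eqnarray*}
Let $x_0$ be the value of $x$ at the center of the disc. Testing the equation for $x$ with $(x-x_0)\eta^2|\delta x|^2$, and doing the same for its translate, we get for small $\omega$
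$$\int\eta^2A^{2\alpha}|\delta x|^2\le C\omega^2I+C\int\eta^2F^2|\delta x|^2+C_\eta\:.$$
The function $A^2+F^2$ is bounded in $L^\beta$ with $\beta>1$, and $W^{1,2}$ embeds compactly in $L^{2\beta/(\beta-1)}$. Hence for each $\epsilon>0$,
$$\int\eta^2(A^2+F^2)|\delta Y|^2\le\epsilon I+C_{\epsilon,\eta}\:.$$
Taking $\omega$ and $\epsilon$ small, we see that $I$ is bounded independently of the step. So $Y\in W^{2,2}$.

The equations can now be expanded almost everywhere. With $\Delta^Tx$ the part of $\Delta x$ tangent to $S$, they say that for every unit vector $v$ tangent to $S$,
$$h(\Delta^Tx,v)+w_\alpha\langle\Delta^Tx,v\rangle+\langle dx(\nabla w_\alpha),v\rangle=O(|dY|^2)\:,$$
$$(N^2+w_\beta)\Delta t+dt(\nabla w_\beta)=O(|dY|^2)\:.$$
The normal part of $\Delta x$ is $O(|dx|^2)$. Also $|\nabla w_\alpha||dx|\le2(\alpha-1)(1+w_\alpha)|\nabla^2x|$, and similarly for $t$. The leading coefficients are bounded below by multiples of $1+w_\alpha$ and $1+w_\beta$. Dividing by them gives
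$$\Delta Y={\cal B}\cdot\nabla^2Y+O(|dY|^2)\:,\qquad|{\cal B}|\le C(\alpha-1)\:,$$
which is \rf{ineq}. For $\alpha$ near $1$, the operator $\Delta-{\cal B}\cdot\nabla^2$ is a small perturbation of $\Delta$ on both $W^{2,2}$ and $W^{2,4}$. Since $|dY|^2\in L^4$, it follows as in \cite{SU} that $Y\in W^{2,4}\subset C^{1,1/2}$. The coefficients are smooth functions of $(Y,dY)$, so Schauder theory shows that $Y$ is smooth. {\bf q.e.d.}\\[4mm]
The next lemma controls a stress tensor by its trace. It is important that the constant does not depend on the conformal structure.

\begin{lemma}
\label{stress}
Let $T$ be a smooth, symmetric, divergence free tensor on $(\Sigma,\gamma_j)$ which is $L^2$ orthogonal to all TT tensors. Then
$$\|T^\circ\|_{L^1}\le C\|\tr T\|_{L\log L}\:,$$
where $C$ depends only on the genus of $\Sigma$.
\end{lemma}
{\it Proof.} Let $\kappa\in\{1,0,-1\}$ be the curvature and let $\tau=\tr T$. Solve
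$$\Delta\phi+2\kappa\phi=-\tau\:,$$
after subtracting the mean value of $\tau$ if $\kappa=0$. This is possible on the sphere because a first eigenfunction $\ell$ has Hessian $-\ell\gamma$, so that $\int\tau\ell=-\int\langle T,\nabla^2\ell\rangle=0$. We have
$$\dv(\nabla^2\phi)^\circ=\frac12d(\Delta\phi+2\kappa\phi)=-\frac12d\tau=\dv T^\circ\:.$$
Thus $T^\circ-(\nabla^2\phi)^\circ$ is TT. It is also orthogonal to all TT tensors, so $T^\circ=(\nabla^2\phi)^\circ$. On the sphere, $\Delta+2$ and the trace free Hessian are the operators which appear in the representation formula of \cite{P}.

We claim that the linear map $\tau\mapsto(\nabla^2\phi)^\circ$ has norm at most $C/(q-1)$ on $L^q$ for $1<q\le2$. On the sphere, where we first project off the first eigenspace, this is the Calder\'on--Zygmund inequality. In the other cases we lift $\phi$ to the universal cover. On concentric discs there,
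$$\|\nabla^2\phi\|_{L^q(B_r)}\le\frac{C}{q-1}\Bigl(\|\Delta\phi\|_{L^q(B_{2r})}+r^{-2}\|\phi\|_{L^q(B_{2r})}\Bigr)\:,$$
for all $r$ if $\kappa=0$ and for $r=1$ if $\kappa=-1$. Raise this to the power $q$ and integrate over all centers in a fundamental domain. We obtain the same inequality, with another absolute constant, for the norms over $\Sigma$. If $\kappa=0$, we let $r\rightarrow\infty$. If $\kappa=-1$, we use the resolvent bound $\|\phi\|_{L^q}\le\frac12\|\tau\|_{L^q}$. This proves the claim.

By Yano's theorem \cite{Ya}, an operator with these $L^q$ bounds on a finite measure space maps $L\log L$ to $L^1$, with a norm depending only on $C$ and the total measure. The area of $\Sigma$ is determined by its genus. {\bf q.e.d.}\\[4mm]
We come to the main estimate.

\begin{prop}
\label{key}
As $m\rightarrow\infty$, the maps $Y=Y_m$ satisfy
\begin{equation}
\label{small}
\int_\Sigma w_\alpha|dx|^2+w_\beta|dt|^2\rightarrow0\:,\qquad\int_\Sigma|(Y^*g)^\circ|\rightarrow0\:,
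\end{equation}
and $\int_\Sigma|dY|^2$ remains bounded.
\end{prop}
{\it Proof.} The first limit follows from \rf{elem}, \rf{ent} and \rf{bounds}.

Under a variation ${\dot\gamma}$ of the metric, $\frac12\int{\cal L}$ changes by $-\frac12\int\langle T,{\dot\gamma}\rangle$, where
$$T=Y^*g+w_\alpha\:dx\cdot dx-w_\beta\:dt\otimes dt-\frac12{\cal L}\gamma\:.$$
Since $Y$ is smooth and critical, invariance under diffeomorphisms gives $\dv T=0$. Up to a Lie derivative of $\gamma$, every TT tensor is tangent to the family $\gamma_j$. Criticality in $j$ therefore says that $T+T_P/m$ is orthogonal to all TT tensors. Its trace is
$$\tau=\bigl(w_\alpha|dx|^2-R_\alpha(|dx|^2)\bigr)-\bigl(w_\beta|dt|^2-R_\beta(|dt|^2)\bigr)\:.$$
By \rf{elem}, $|\tau|\le(\alpha-1)(1+|dx|^2)^\alpha+(\beta-1)(1+|dt|^2)^\beta$, and so
$$\int|\tau|\log(e+|\tau|)\le C(\alpha-1)+CE_p'\rightarrow0\:.$$
Hence $\|\tau\|_{L\log L}\rightarrow0$. Lemma \ref{stress} and \rf{TP} give $\|T^\circ\|_{L^1}\rightarrow0$. Together with the first limit in \rf{small}, this proves the second.

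Let $\varepsilon=h(dx,dx)-N^2|dt|^2$ be the Lorentzian energy density. A non negative symmetric tensor $a$ on a surface satisfies $\sqrt2\,|a^\circ|\le\tr a$, with equality if it has rank one. Now $Y^*g$ is the difference of the non negative tensor $x^*h$ and the tensor $N^2dt\otimes dt$, which has rank at most one. It follows that
\begin{equation}
\label{pos}
\varepsilon\ge-\sqrt2\:|(Y^*g)^\circ|\:.
\end{equation}
On the other hand, $E_p\le C_0$ and $P\ge0$ give $\int\varepsilon\le2C_0+\int R_\beta(|dt|^2)=2C_0+o(1)$. By \rf{pos} and \rf{small}, we conclude that
\begin{equation}
\label{abs}
\int_\Sigma|\varepsilon|\le2C_0+o(1)\:.
\end{equation}

Now take $\varphi=e^{at}$ in \rf{teq}, where $a>0$ is a constant. Since $h(dx,dx)=N^2|dt|^2+\varepsilon$, we get
$$a\int e^{at}N^2|dt|^2\le C_1\int e^{at}\bigl(N^2|dt|^2+|\varepsilon|\bigr)\:,$$
where $C_1$ depends only on $g$. Choose $a=C_1+1$ and recall that $|t|\le2$. Then \rf{abs} bounds $\int|dt|^2$, and hence also $\int h(dx,dx)$. {\bf q.e.d.}\\[4mm]
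We will use the main estimate of \cite{SU} in the following form. There is $\epsilon_0>0$ such that, if $Y$ satisfies \rf{ineq} on a disc $D$ with $\alpha$ near $1$, then
\begin{equation}
\label{eps}
\int_D|dY|^2\le\epsilon_0\quad\mbox{implies}\quad\|dY\|_{W^{1,4}(D')}\le C\|dY\|_{L^2(D)}\:.
\end{equation}
Here $D$ is rescaled to unit size, its metric is close to the Euclidean one, and $D'$ is the concentric disc of half the radius. The proof uses nothing about $Y$ except \rf{ineq} and the fact that it is bounded. One applies the $W^{2,4/3}$ estimate to a cutoff of $Y$ minus its mean value, and absorbs the two terms of \rf{ineq} using the smallness of $\alpha-1$ and of $\|dY\|_{L^2}$. One then applies the $W^{2,2}$ and $W^{2,4}$ estimates on smaller discs. On $S^2$, the first step without a cutoff shows that a solution of \rf{ineq} with $\int|dY|^2\le\epsilon_0$ is constant. These statements apply in particular to harmonic maps into $[-2,2]\times S$.

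The usual proof that point singularities are removable relies on the target metric being definite, so we give another.

\begin{lemma}
\label{remove}
Let $Y$ be a smooth solution of \rf{zmc} on a punctured disc, with values in $[-2,2]\times S$ and with $\int|dY|^2<\infty$. Then $Y$ extends smoothly over the puncture.
\end{lemma}
{\it Proof.} Use cylindrical coordinates $z=e^{-r-i\theta}$. By \rf{eps}, $|dY|\rightarrow0$ as $r\rightarrow\infty$. As in \cite{Pa}, put $\Theta(r)=\int|Y_\theta|^2d\theta$. Then
$$\frac12\Theta''=\int|Y_{r\theta}|^2+|Y_{\theta\theta}|^2+\langle Y_\theta,(\Delta Y)_\theta\rangle\:d\theta\:,$$
and the harmonic map equation gives $|(\Delta Y)_\theta|\le C(|dY|^2|Y_\theta|+|dY||dY_\theta|)$. By Wirtinger's inequality, $\Theta''\ge\Theta$ for large $r$. Hence $\Theta\le Ce^{-r}$.

Conformality gives $h(x_r,x_r)=N^2t_r^2+g(Y_\theta,Y_\theta)$. Therefore
$$|dY|^2\le C(|dt|^2+|Y_\theta|^2)\:,\qquad|\Delta t|\le C_2(|dt|^2+|Y_\theta|^2)\:.$$
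Let $a=C_2+1$ and $t_0=t(r_0,0)$. Multiply $\Delta t$ by $\sinh a(t-t_0)$ and integrate over $r\ge r_0$. The boundary term at infinity vanishes, and $|t-t_0|\le C\Theta(r_0)^{1/2}$ on the circle $r=r_0$. We obtain
$$\int_{r\ge r_0}|dt|^2\le C\int_{r_0}^\infty\Theta\:dr+C\Theta(r_0)^{1/2}\le Ce^{-r_0/2}\:.$$
The same bound then holds for $\int_{r\ge r_0}|dY|^2$. By \rf{eps}, $|dY|\le C|z|^{-3/4}$ in the original coordinate. So $Y$ is a weak solution on the whole disc with $dY\in L^{5/2}$, and it is smooth by the usual bootstrap. {\bf q.e.d.}\\[4mm]
{\it Proof of Theorem \ref{T1}.} We first find a closed zero mean curvature surface in $[-2,2]\times S$. We pass to subsequences without comment.

Consider case (i), and let $\mu_m=\max|dY_m|$. If $\mu_m$ is bounded, then by \rf{eps} the maps converge in $C^1$. The weights $w_\alpha$ and $w_\beta$ tend uniformly to zero, so the limit is harmonic. It is weakly conformal by \rf{small}. It is not constant, because each $Y_m$ is non constant and so has $\int|dY_m|^2>\epsilon_0$.

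If $\mu_m\rightarrow\infty$, we dilate the domain by $\mu_m$ about a point where the maximum is attained. By \rf{eps}, the rescaled maps converge in $C^1_{loc}$ to a map $Y=(t,x)$ defined on ${\bf C}$, with $|dY(0)|=1$. By Proposition \ref{key}, $Y$ is weakly conformal and $\int|dY|^2<\infty$. By \rf{pos}, $N^2|dt|^2\le h(dx,dx)$, so $dx(0)\ne0$. Hence there is $c>0$ such that $|dx_m|\ge c\mu_m$ on a disc of radius $c/\mu_m$. The first limit in \rf{small} now gives $w_\alpha(c^2\mu_m^2)\rightarrow0$, and thus
$$(\beta-1)\log\mu_m\le(\alpha-1)\log\mu_m\rightarrow0\:.$$
So the weights again tend uniformly to zero, and $Y$ is harmonic. By Lemma \ref{remove} it extends to a non constant solution of \rf{zmc} on $S^2$.

In case (ii) we first control the conformal structures, as in \cite{SY}. Suppose that $(\Sigma,\gamma_{j_m})$ had a closed geodesic whose length tends to zero. The shortest such geodesic would have a collar conformal to $S^1\times[0,l_m]$, with $l_m\rightarrow\infty$. The map $x_m$ takes each circle of the collar to a non contractible loop in $S$, whose length is bounded below. This would give $\int|dx_m|^2\ge c\,l_m$, contradicting Proposition \ref{key}. By Mumford's compactness theorem \cite{Tr}, after composing with diffeomorphisms we can assume that the metrics converge smoothly.

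By \rf{eps} and Proposition \ref{key}, the maps then converge in $C^1_{loc}$ away from a finite set. As before, the limit $Y$ is harmonic and weakly conformal there, and it extends over the finite set by Lemma \ref{remove}. We can choose generators of $\pi_1(\Sigma)$ which avoid this set. Hence, for large $m$, the maps $Y$ and $Y_m$ induce conjugate homomorphisms of fundamental groups. So $Y$ maps $\pi_1(\Sigma)$ isomorphically onto a conjugate of $G$, and in particular it is not constant.

We now show that, in either case, the image of $Y$ lies in $U$, where the metric was not changed. Write $Y^*g=\lambda\gamma$, and choose an orthonormal frame on $\Sigma$ with $dt(e_2)=0$. The vectors $dx(e_1)$ and $dx(e_2)$ are orthogonal for $h$, with squared lengths $\lambda+N^2|dt|^2$ and $\lambda$. By (A), there is $c>0$ such that
$$\partial_th(dx,dx)\le-2c\lambda+C|dt|^2$$
holds wherever $t\ge1-c$. On that set the equation for $t$ gives
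$$\dv(N^2\nabla t)=N\partial_tN|dt|^2-\frac12\partial_th(dx,dx)\ge c\lambda-C|dt|^2\:.$$
If $\max t\ge1$, the strong maximum principle shows that $t$ is constant. Then $\lambda=0$, and $Y$ is constant, which is false. So $t<1$, and in the same way $t>-1$.

The statement about the singular set is Proposition \ref{sing} below. {\bf q.e.d.}
\bigskip

It remains to examine a zero mean curvature surface near its singular points. We use the theorem of Hartman and Wintner \cite{HW}. It says that a vector valued solution of $|\Delta y|\le C(|y|+|dy|)$ which vanishes at a point either vanishes nearby, or has a non zero homogeneous harmonic polynomial as its leading Taylor term.

\begin{prop}
\label{sing}
The singular set of a closed zero mean curvature surface in $U$ is closed and is contained in a countable union of smooth arcs.
\end{prop}
{\it Proof.} Applying the theorem just quoted to $Y-Y(q)$ shows that the zeros $q$ of $dY$ are isolated. Their complement $\Sigma'$ is therefore connected. The singular set is the zero set of the bivector $J=dY(e_1)\wedge dY(e_2)$.

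Suppose that $J$ vanishes to infinite order at $q\in\Sigma'$. The image of $dY(q)$ is a line. Choose coordinates $(\sigma,y)$ on $M$ in which the geodesic through $Y(q)$ tangent to this line is the $\sigma$ axis. The Christoffel symbols $\Gamma^y_{\sigma\sigma}$ vanish on the axis, so along the surface $|\Delta y|\le C(|y|+|dy|)$. At $q$ we have $y=0$, $dy=0$ and $d\sigma\ne0$. If $y$ did not vanish near $q$, its leading term would be a harmonic polynomial $y_0$ of degree at least two. The vanishing of $J$ would give $d\sigma(q)\wedge dy_0=0$, so $y_0$ would depend on only one linear coordinate. This is impossible. Hence $y$ and $J$ vanish near $q$.

The set where $J$ vanishes to infinite order is thus open and closed in $\Sigma'$. If it were all of $\Sigma'$, we would have $\lambda\equiv0$ and so $|\Delta t|\le C|dt|^2$. The maximum principle would make $t$, and then $Y$, constant. So $J$ has finite order at every point of $\Sigma'$. A zero of order $k$ lies in the regular zero set of some derivative of order $k-1$ of a component of $J$, and countably many arcs cover these sets. {\bf q.e.d.}
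\bigskip

We close with some examples. For a warped product $g=-dt^2+a(t)^2h$, the time coordinate of a harmonic map satisfies
\begin{equation}
\label{warp}
\Delta t=-aa'\,h(dx,dx)\:.
\end{equation}
Suppose that $ta'<0$ for $t\ne0$. Multiplying \rf{warp} by $t$ and integrating shows that every closed zero mean curvature surface lies in the slice $t=0$. For these metrics, Theorem \ref{T1} reduces to the existence of branched minimal surfaces in $(S,h)$ proved in \cite{SU,SU2,SY}. If instead $a'$ never vanishes, integrating \rf{warp} shows that there is no closed zero mean curvature surface at all. So both barriers are needed.

Finally, consider the metric
$$g=-dt^2+a(t)^2\:d{\cal S}^2+b(t)^2\:d\theta^2$$
on ${\bf R}\times S^2\times S^1$, where $d{\cal S}^2$ is the round metric. Assume that $a'>0$ everywhere and that $t(a^2b)'<0$ for $t\ne0$. The early slices have positive mean curvature, the late ones have negative mean curvature, and the slice $t=0$ is maximal. On a harmonic sphere, $\theta$ lifts to a real function with $\dv(b^2\nabla\theta)=0$, so it is constant. Equation \rf{warp} then shows that the whole map is constant. Thus the barriers which suffice for a maximal hypersurface do not suffice for part (i) of Theorem \ref{T1}.

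\end{document}
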